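\documentclass{article}

\usepackage{amsfonts, amsmath, amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{tikz}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}

\begin{document}

\title{Adding Giroux torsion as a sum over resolved crossings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the Lutz twist along a pre-Lagrangian torus extends to a linear operator on the $\Z_2$ vector space spanned by the tight contact structures on a 3-manifold. The operator is defined by resolving crossings of curves on an annulus, and depends only on the smooth isotopy class of the torus. It follows that, on any 3-manifold, removing Giroux torsion preserves tightness, and that twists along smoothly isotopic tori are isotopic as soon as one of them is tight. We also disprove a conjecture of Shah and Simone on when adding Giroux torsion preserves tightness, by means of a Stein fillable Seifert fibred example.
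\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns a basic operation of 3-dimensional contact topology, the addition of Giroux torsion along a torus. It also concerns an elementary identity between curves on an annulus, which turns out to govern that operation.

\subsection{A question about twisting along tori}

Let $P$ be a pre-Lagrangian torus in a contact 3-manifold $(M,\xi)$. We may cut along $P$ and insert a thickened torus in which the contact planes make $n$ half-turns. Call the result $\xi^{P,n}$. This is a \emph{Lutz twist}, and for $n=2$ it is known as \emph{adding Giroux torsion}. When is the result tight?

Shah and Simone ask this in \cite[Question 1]{SS}, and propose the following answer \cite[section 1.2]{SS}.

\begin{conj}[Shah--Simone]
\label{conj:SS}
Let $T$ be a convex incompressible torus in a tight contact 3-manifold. If every thickened torus neighbourhood of $T$ with convex boundary is universally tight, then adding Giroux torsion along $T$ gives a tight contact structure.
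\end{conj}

Two more basic questions lie behind this one. Does the outcome depend on which pre-Lagrangian torus we pick in a given smooth isotopy class? And can twisting \emph{create} tightness? The difficulty in the first is that a smooth isotopy ignores the contact structure. The difficulty in the second is that every overtwisted disc may cross $P$, and so be cut apart by the twist.

We answer both questions, and settle the conjecture.

\begin{thm}
\label{thm:rough1}
Let $(M,\xi)$ be any contact 3-manifold, possibly noncompact or with boundary. If $\xi^{P,n}$ is tight, then $\xi$ is tight, and $\xi^{Q,n}$ is isotopic to $\xi^{P,n}$ for every pre-Lagrangian torus $Q$ smoothly isotopic to $P$.
\end{thm}

\begin{thm}
\label{thm:rough2}
Conjecture \ref{conj:SS} is false, even for closed Stein fillable contact manifolds.
\end{thm}

The idea behind theorem \ref{thm:rough1} is to twist along \emph{every} convex torus, at the price of obtaining a formal sum of contact structures. Near a convex torus, a tight contact structure is encoded by a set of arcs on an annulus. We lay $n$ core circles over these arcs and add up, mod $2$, all ways of resolving the crossings. Moving the torus through a bypass then comes down to the identity in figure \ref{fig:bigon}.

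\begin{figure}[ht]
\begin{center}
\begin{tikzpicture}[scale=0.75, string/.style={thick, draw=red}]
\draw [string] (-1,0.5) .. controls (-0.4,-0.8) and (0.4,-0.8) .. (1,0.5);
\draw [string] (-1,-0.5) .. controls (-0.4,0.8) and (0.4,0.8) .. (1,-0.5);
\node at (1.8,0) {$=$};
\begin{scope}[xshift=3.6cm]
\draw [string] (-1,0.5) -- (1,0.5);
\draw [string] (-1,-0.5) -- (1,-0.5);
\end{scope}
\node at (5.4,0) {$+$};
\begin{scope}[xshift=7.2cm]
\draw [string] (-1,0.5) -- (-0.2,0.5) arc (90:-90:0.5) -- (-1,-0.5);
\draw [string] (1,0.5) arc (90:270:0.5);
\end{scope}
\node at (9,0) {$+$};
\begin{scope}[xshift=10.8cm]
\draw [string] (-1,0.5) arc (90:-90:0.5);
\draw [string] (1,0.5) -- (0.2,0.5) arc (90:270:0.5) -- (1,-0.5);
\end{scope}
\node at (12.6,0) {$+$};
\begin{scope}[xshift=14.4cm]
\draw [string] (-1,0.5) arc (90:-90:0.5);
\draw [string] (0,0) circle (0.3);
\draw [string] (1,0.5) arc (90:270:0.5);
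\end{scope}
\end{tikzpicture}
\caption{Resolving a bigon. The two middle terms cancel, and the last is overtwisted.}
\label{fig:bigon}
\end{center}
\end{figure}

\subsection{Relations to earlier work}

Colin--Giroux--Honda \cite{CGH} showed that all tight contact structures on a closed 3-manifold arise from finitely many by Lutz modifications along tori transverse to the contact planes. They also showed that bounding the Giroux torsion leaves finitely many up to diffeomorphism.

For universally tight structures, twisting along incompressible pre-Lagrangian tori is controlled by Colin's gluing theorem \cite{Co99}; see also \cite{HKM}. That method works in the universal cover, so it does not apply to virtually overtwisted structures. For those, particular families have been analysed, such as torus knot complements \cite{EMM} and plumbed manifolds \cite{SS}, and adding torsion sometimes preserves tightness and sometimes destroys it. Independence of the choice of torus is asserted, for incompressible tori, in the introduction to \cite{SS}; we know of no earlier proof.

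Lisca--Stipsicz \cite{LS} showed that a Lutz twist can be undone by Legendrian surgeries when enough torsion is present. For closed $M$, one can therefore approach the tightness of $\xi$ in theorem \ref{thm:rough1} through Wand's work on Legendrian surgery \cite{Wa}. That route is not available when $M$ has boundary, since Legendrian surgery can then destroy tightness \cite{H02}, and it does not compare different tori. We use neither \cite{LS} nor \cite{Wa}.

The encoding of circle-invariant contact structures by curves is due to Lutz \cite{Lu}, and the role of contractible curves to Giroux \cite{Gi01}. Our sum is Kauffman's bracket \cite{Ka}, with its variable set to $1$ and coefficients reduced mod $2$. Mathews--Schoenfeld \cite{MS} applied mod $2$ sums of oriented resolutions, with contractible loops set to zero, to sutures on surfaces; lemma \ref{lem:bigon} is an unoriented counterpart of their Reidemeister move calculation. The vertical annulus argument in section \ref{sec:layers} follows Etnyre--Honda \cite{EH}.

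Section \ref{sec:tori} collects what we need about contact structures near tori. Section \ref{sec:operator} defines the sum over resolutions and states the theorems precisely. Section \ref{sec:properties} gives the local properties of the sum, and section \ref{sec:moving} proves its invariance under isotopy of the torus. The counterexample occupies section \ref{sec:example}.

\section{Contact structures near tori}
\label{sec:tori}

\subsection{Lutz twists}

Let $M$ be an oriented 3-manifold. Tori are embedded in its interior, and isotopies have compact support in its interior. A contact structure is a positive contact plane field, which we require to be coorientable only along the tori under discussion. If $\xi$ is cooriented and the number $n$ below is even, then all our constructions carry the coorientation along, and all statements hold for cooriented structures.

The \emph{linear model} is $T^2\times\R$, with coordinates $x,y\in\R/\Z$ and $\theta\in\R$, and contact form
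\begin{equation}
\label{eqn:linear}
\cos\theta\,dy+\sin\theta\,dx.
\end{equation}

\begin{defn}
A torus $P\subset(M,\xi)$ is \emph{pre-Lagrangian} if it has a neighbourhood identified with $T^2\times[\theta_0-\epsilon,\theta_0+\epsilon]$ in the linear model, with $P=\{\theta=\theta_0\}$. The \emph{Lutz twist} $\xi^{P,n}$ is obtained by lengthening this interval by $n\pi$.
\end{defn}

Up to isotopy, $\xi^{P,n}$ does not depend on the neighbourhood, and for even $n$ it is homotopic to $\xi$ as a plane field \cite[section 1.4]{CGH}. It is unchanged when $P$ is slid to another level of $\theta$.

\subsection{Invariant regions}

Let $\Sigma$ be a compact connected oriented surface with boundary. An $S^1$-invariant form on $\Sigma\times S^1$ can be written $\lambda+u\,dy$, where $\lambda$ is a 1-form and $u$ a function on $\Sigma$. The contact condition is
\begin{equation}
\label{eqn:contact}
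u\,d\lambda+\lambda\wedge du>0.
\end{equation}
So the \emph{zero set} $u^{-1}(0)$ is cut out regularly, and away from it the condition says $d(\lambda/u)>0$. The next two lemmas are relative versions of results in \cite{Lu, Gi01}.

\begin{lem}
\label{lem:lutz}
Let an invariant contact form be given near $\partial\Sigma\times S^1$, such that $u|_{\partial\Sigma}$ has only simple zeroes. Let $E\neq\emptyset$ be the regular zero set of an extension of $u$ to $\Sigma$. Then the form extends to an invariant contact form with zero set $E$. Up to isotopy rel boundary, the resulting contact structure depends only on the isotopy class of $E$ rel boundary.
\end{lem}

\begin{proof}
Extend $\lambda$ over a neighbourhood of $E$ so that $\lambda\wedge du>0$ along $E$. Then \eqref{eqn:contact} holds near $E\cup\partial\Sigma$. For small $\epsilon$, let $R$ be a component of $\{|u|\geq\epsilon\}$, so that $\beta=\lambda/u$ is defined near $\partial R$. The part of $\partial R$ on which $|u|=\epsilon$ is nonempty, and contributes a positive amount of order $1/\epsilon$ to $\int_{\partial R}\beta$. The rest contributes $O(\log(1/\epsilon))$. So the integral is positive, and $d\beta$ extends to an area form on $R$ with that total area. Hence $\beta$ extends to a primitive of this area form, and we put $\lambda=u\beta$ on $R$.

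Given two extensions with isotopic zero sets, an isotopy of $\Sigma$ and multiplication by a positive function make their functions $u$ equal. For fixed $u$, condition \eqref{eqn:contact} is convex in $\lambda$, and Gray's theorem applies.
\end{proof}

\begin{lem}
\label{lem:loop}
If $E$ is disconnected and has a component bounding a disc, then the contact structure of lemma \ref{lem:lutz} is overtwisted.
\end{lem}

\begin{proof}
Take an innermost such component, and a circle $c$ just outside it. Choose oriented coordinates $(r,\phi)$ near $c=\{r=0\}$, and prescribe the form $u(r\,d\phi+dy)$ there. Both sides of $c$ meet $E$, so lemma \ref{lem:lutz} extends the form over each of them. The disc bounded by $c$ in $\Sigma\times\{0\}$ is then tangent to the contact planes along its boundary.
\end{proof}

From now on $A$ denotes an annulus.

\begin{defn}
An \emph{invariant region} in $(M,\xi)$ is an embedded $X=A\times S^1$, in the interior of $M$, on which $\xi$ is defined by an invariant form whose zero set $D$ is nonempty and transverse to $\partial A$. A \emph{subregion} is an invariant region $A'\times S^1$, where $A'\subset A$ is an essential subannulus.
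\end{defn}

Suppose a core circle $c\subset A$, with coordinate $s$, meets $D$ transversely in a nonempty set. The characteristic foliation of $c\times S^1$ is directed by $u\,\partial_s-\lambda(\partial_s)\,\partial_y$, and $u$ has simple zeroes on $c$. So this torus is convex, with one dividing curve, a fibre, over each arc of $c\setminus D$.

\subsection{Convex tori and layers}

A \emph{layer} is a contact thickened torus with convex boundary. A \emph{basic slice} is a tight, minimally twisting layer with two dividing curves on each boundary torus, whose two boundary slopes are neighbours in the Farey graph. We rely on the following standard results.

\begin{enumerate}
\item[(F1)]
A generic torus is convex \cite{Gi91}. If it has a contractible dividing curve, then each of its neighbourhoods is overtwisted \cite{Gi01}. Otherwise, by Giroux flexibility, it can be moved through convex tori, inside any given $I$-invariant neighbourhood, into standard form \cite[section 3.2]{H00}. A neighbourhood of it is then an invariant region, with form $\cos(2\pi kx)\,dt+\sin(2\pi kx)\,dy$.

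\item[(F2)]
In any contact 3-manifold, two smoothly isotopic convex tori are joined by a sequence of convex tori $T_0,\ldots,T_m$ in which consecutive terms are disjoint and cobound a layer. Each of these layers is either $I$-invariant, or obtained by attaching one bypass to one of its ends \cite{Co97, Gi00, H02}.

\item[(F3)]
Suppose a tight layer $A\times S^1$ is invariant near its boundary, and the dividing curves on both ends are fibres. Then it is isotopic rel boundary to an invariant one. This follows from the classification in \cite[Theorem 2.2, sections 5.2--5.3]{H00}. Indeed, the nonrotative layers are the invariant ones whose zero set consists of arcs, some of them spanning. Every other tight layer is a union of two nonrotative layers and an invariant layer whose zero set consists of two boundary-parallel arcs and some core circles.

\item[(F4)]
A bypass attached to a torus with two essential dividing curves, along an arc running across both complementary annuli, produces a basic slice. Up to diffeomorphism and Giroux flexibility at the boundary, every basic slice is the subset
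\[
\epsilon\sin 2\pi y\;\leq\;\theta\;\leq\;\pi/2+\epsilon\sin 2\pi x
\]
of the linear model \cite[sections 3.4, 4.3]{H00}. In particular it is universally tight.
\end{enumerate}

\section{The twisting operator}
\label{sec:operator}

\subsection{Definition of the vector space}

Fix a smooth isotopy class $\T$ of tori in $M$, and an integer $n\geq1$. The tori need not be incompressible.

\begin{defn}
The $\Z_2$ vector space $V(M,\T)$ has as basis the isotopy classes of tight contact structures on $M$ which are coorientable along $\T$. We write $[\xi]$ for the basis element given by a tight $\xi$, and set $[\xi]=0$ when $\xi$ is overtwisted.
\end{defn}

No further relations are imposed. Thus $[\xi]=[\xi']$ means exactly that $\xi$ and $\xi'$ are either both overtwisted, or tight and isotopic.

\subsection{Resolving crossings}

Let $X=A\times S^1$ be an invariant region for $\xi$, with core torus in $\T$ and zero set $D$. Let $C$ be a union of $n$ disjoint core circles in the interior of $A$, transverse to $D$. Each crossing of $C\cup D$ can be smoothed in two ways. A choice at every crossing gives a nonempty embedded 1-manifold $E$, which we call a \emph{resolution}.

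Let $v$ be a function with regular zero set $C$, equal to $1$ near one end of $A$ and to $(-1)^n$ near the other. Every resolution is the regular zero set of a perturbation of $uv$ near its saddle points at the crossings. Multiply the contact form by $(-1)^n$ near the second end of $X$; this does not change the plane field. Lemma \ref{lem:lutz} now gives a contact structure $\xi_E$ on $M$, equal to $\xi$ outside $X$, and invariant with zero set $E$ on $X$.

\begin{defn}
The \emph{resolution sum} of $\xi$ in $X$ is
\[
Z_n(\xi,X)=\sum_{E\text{ a resolution of }C\cup D}[\xi_E]\;\in\;V(M,\T).
\]
\end{defn}

We check in section \ref{sec:properties} that it is independent of $C$. It vanishes whenever $\xi$ has an overtwisted disc outside $X$, since that disc survives in every term.

\subsection{Statements of main theorems}

\begin{thm}
\label{thm:operator}
There is a linear map $Z_n\colon V(M,\T)\to V(M,\T)$ such that, for every contact structure $\xi$, tight or overtwisted:
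\begin{enumerate}
\item[(i)] $Z_n[\xi]=Z_n(\xi,X)$ for every invariant region $X$ with core torus in $\T$;
\item[(ii)] $Z_n[\xi]=[\xi^{P,n}]$ for every pre-Lagrangian torus $P\in\T$.
\end{enumerate}
\end{thm}

The next statement contains theorem \ref{thm:rough1}.

\begin{thm}
\label{thm:twists}
Let $P,Q$ be smoothly isotopic pre-Lagrangian tori in $(M,\xi)$.
\begin{enumerate}
\item[(i)] If $\xi^{P,n}$ is tight, then so is $\xi^{P,k}$ for $0\leq k\leq n$.
\item[(ii)] Either $\xi^{P,n}$ and $\xi^{Q,n}$ are both overtwisted, or they are tight and isotopic.
\item[(iii)] If $M$ is closed and connected, $\xi$ is cooriented and $n$ is even, then they are isotopic in both cases.
\end{enumerate}
\end{thm}

So the values of $n$ for which the twist is tight form an initial segment of $\{0,1,2,\ldots\}$, determined by $\xi$ and $\T$. We do not determine which segments occur. The theorem applies in particular to link complements: a loose Legendrian or transverse link remains loose after a twist along any pre-Lagrangian torus disjoint from it.

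Finally, here is the precise form of theorem \ref{thm:rough2}.

\begin{thm}
\label{thm:example}
The Seifert fibred space $Y=M(-3;\frac13,\frac23,\frac13,\frac23)$ carries a Stein fillable contact structure $\xi$, with an incompressible pre-Lagrangian torus $P$, such that:
\begin{enumerate}
\item[(i)] every layer in $(Y,\xi)$ whose core is smoothly isotopic to $P$ is universally tight;
\item[(ii)] $\xi^{Q,n}$ is overtwisted for every $n\geq1$ and every pre-Lagrangian torus $Q$ smoothly isotopic to $P$.
\end{enumerate}
\end{thm}

Here $M(e;r_1,\ldots,r_k)$ denotes surgery on an unknot with coefficient $e$, and on $k$ of its meridians with coefficients $-1/r_i$.

\section{Properties of the resolution sum}
\label{sec:properties}

\subsection{Well-definition}

\begin{lem}
\label{lem:bigon}
The sum $Z_n(\xi,X)$ is independent of $C$.
\end{lem}

\begin{proof}
Any two choices of $C$ are isotopic in $A$. In a generic isotopy, $C\cup D$ changes by isotopies rel boundary, and by finitely many births and deaths of bigons between $C$ and $D$. By lemma \ref{lem:lutz}, we need only consider the bigons.

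Fix a smoothing of all crossings except the two corners of a bigon. The four remaining resolutions are those of figure \ref{fig:bigon}. The first is the corresponding resolution of the diagram without the bigon. The second and third are isotopic, so they cancel mod $2$. The fourth is zero by lemma \ref{lem:loop}.
\end{proof}

\begin{lem}
\label{lem:subregion}
If $X'$ is a subregion of $X$, then $Z_n(\xi,X')=Z_n(\xi,X)$.
\end{lem}

\begin{proof}
Choose $C$ in the smaller annulus. Each contact structure built in $X'$ is invariant on all of $X$, with the corresponding resolution as its zero set. By lemma \ref{lem:lutz} the sums agree term by term.
\end{proof}

Note also that the sum depends only on the circle action on $X$, up to reversal, and not on a trivialisation $X=A\times S^1$.

\subsection{The pre-Lagrangian case}

\begin{lem}
\label{lem:prelag}
Suppose an invariant region $X$ contains a linear neighbourhood of a pre-Lagrangian torus $P$ parallel to $\partial X$, and the circle acts on that neighbourhood by translations of $T^2$. Then $Z_n(\xi,X)=[\xi^{P,n}]$. Every pre-Lagrangian torus lies in such a region.
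\end{lem}

\begin{proof}
After a linear change of coordinates on $T^2$ and a reparametrisation of $\theta$, the action is generated by $\partial_y$, and $u$ is a nonzero multiple of $\cos\theta$. Slide $P$ so that $u\neq0$ on it. The twisted structure is still invariant. Its zero set consists of $D$ and $n$ new core circles, since $\cos\theta$ vanishes once in each half-turn. Take these circles for $C$. Then $C\cup D$ has no crossings, and the sum has the single term $[\xi^{P,n}]$.

For the last statement, any linear neighbourhood of $P$ has an interior level foliated by closed leaves. Translation along those leaves makes the neighbourhood an invariant region, whose zero set includes that level.
\end{proof}

\subsection{Why a sum?}

Take $n=1$, and let $D$ consist of two spanning arcs. There are four resolutions. Two of them insert a half-turn of twisting, with the two possible signs. The other two shift the arcs one step around the annulus, in opposite directions. Nothing near the torus singles out one of the four.

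Now suppose the two arcs join up just outside the annulus, as happens next to a basic slice. Then the two shifts become isotopic, one half-turn becomes overtwisted, and the other is the Lutz twist. Which half-turn survives depends on the sign of the basic slice. The sum gives the right answer for both signs.

\section{Moving the torus}
\label{sec:moving}

\subsection{The layer crossing lemma}

Call an invariant region \emph{thin} if its zero set consists of spanning arcs. Its boundary tori are then convex, with fibres as dividing curves. Every invariant region has a thin subregion: take a neighbourhood of a core circle which crosses $D$.

\begin{lem}[Layer crossing lemma]
\label{lem:crossing}
Let $X_0,X_1$ be disjoint thin invariant regions, adjoining the two ends of a layer $B$. Suppose that
\begin{enumerate}
\item[(a)] $B$ is overtwisted; or
\item[(b)] the dividing curves at the two ends of $B$ are parallel; or
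\item[(c)] $B$ is a basic slice.
\end{enumerate}
Then $Z_n(\xi,X_0)=Z_n(\xi,X_1)$.
\end{lem}

\begin{proof}
In case (a) both sides vanish.

In case (b) we may assume $B$ is tight. The fibres of $X_0$ and $X_1$ are parallel in $B$. So, after reversing one of them if necessary, the two circle actions extend to a free action on $X=X_0\cup B\cup X_1$ with quotient an annulus. By (F3), an isotopy supported in $B$ makes $\xi$ invariant on $X$. This isotopy affects neither sum. Now $X_0$ and $X_1$ are subregions of $X$, and lemma \ref{lem:subregion} applies.

In case (c), by (F4) the interior of $B$ contains a neighbourhood of the model basic slice. Denote the boundary tori of the model by
\[
S_0=\{\theta=\epsilon\sin2\pi y\},\qquad S_1=\{\theta=\pi/2+\epsilon\sin2\pi x\},
\]
and number the regions so that $S_i$ faces $X_i$. The dividing curves of $S_i$ are parallel to the fibres of $X_i$. Let $P=\{\theta=\pi/4\}$.

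Let $X_0'$ extend from just below $S_0$ up to $\theta=\pi/3$. It is an invariant region for translation in $x$. Let $X_1'$ extend from $\theta=\pi/6$ to just above $S_1$. It is an invariant region for translation in $y$. Each $X_i'$ has a thin subregion around $S_i$, so case (b) and lemma \ref{lem:subregion} give $Z_n(\xi,X_i)=Z_n(\xi,X_i')$. Both $X_0'$ and $X_1'$ contain $P$, so by lemma \ref{lem:prelag} both sums equal $[\xi^{P,n}]$.
\end{proof}

\subsection{General isotopies}

\begin{prop}
\label{prop:invariance}
Let $X,X'$ be invariant regions for $\xi$ with core tori in $\T$. Then $Z_n(\xi,X)=Z_n(\xi,X')$. If $\xi$ is overtwisted, this common value is $0$.
\end{prop}

\begin{proof}
Choose convex invariant core tori in $X$ and $X'$, and join them by a sequence $T_0,\ldots,T_m$ as in (F2), with $m\geq1$. Choose $I$-invariant neighbourhoods $U_i$ of the $T_i$, with consecutive ones disjoint.

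If $T_i$ has a contractible dividing curve, put $z_i=0$. Otherwise use (F1) to choose a thin invariant region $X_i\subset U_i$, with boundary transverse to the $I$-direction, and put $z_i=Z_n(\xi,X_i)$. For $X_0$ and $X_m$ we take thin subregions of $X$ and $X'$ around $T_0$ and $T_m$. By lemma \ref{lem:subregion}, it suffices to show $z_i=z_{i+1}$ for each $i$.

If one of $T_i,T_{i+1}$ has a contractible dividing curve, then its neighbourhood contains an overtwisted disc. This disc misses the neighbourhood of the other torus, so $z_i=z_{i+1}=0$.

Otherwise, let $B$ be the layer between $X_i$ and $X_{i+1}$. Up to flexibility at the boundary, it is the layer between $T_i$ and $T_{i+1}$. If it is $I$-invariant, we are in case (b) of lemma \ref{lem:crossing}. So suppose it comes from a bypass, attached along an arc $\gamma$ to a torus with dividing set $\Gamma$. The complement of $\Gamma$ consists of an even number of annuli, and $\Gamma$ cuts $\gamma$ into two subarcs.

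If some annulus is spanned by neither subarc, then it contains an essential curve disjoint from $\Gamma\cup\gamma$. That curve also misses the new dividing set, so we are again in case (b). If every annulus is spanned, then there are exactly two annuli and $\gamma$ runs across both. By (F4) we are in case (c). This proves the first statement.

Now suppose $\xi$ has an overtwisted disc. Any torus can be smoothly isotoped off that disc and then made convex. Run the same argument with such a torus as $T_m$, and with $U_m$ disjoint from the disc. Then $z_m=0$, and hence $Z_n(\xi,X)=0$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:operator}]
By (F1), a tight $\xi$ has an invariant region $X$ with core in $\T$. Set $Z_n[\xi]=Z_n(\xi,X)$. By proposition \ref{prop:invariance} this is independent of $X$. It depends only on the isotopy class of $\xi$, because an ambient isotopy carries $X$ and all the $\xi_E$ along with it. Extend linearly.

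For overtwisted $\xi$, both sides of (i) vanish by proposition \ref{prop:invariance}. So (i) holds for all $\xi$, and (ii) follows from lemma \ref{lem:prelag}.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:twists}]
For $k<n$, the structure $\xi^{P,n}$ is a Lutz twist of $\xi^{P,k}$. So $[\xi^{P,n}]=Z_{n-k}[\xi^{P,k}]$, which gives (i). Part (ii) is the equation $[\xi^{P,n}]=Z_n[\xi]=[\xi^{Q,n}]$. In (iii), both twists are homotopic to $\xi$, so if they are overtwisted they are isotopic by Eliashberg's classification \cite{El89}.
\end{proof}

\section{A counterexample}
\label{sec:example}

\subsection{Building the manifold}

In the linear model \eqref{eqn:linear}, put $a=\tan\theta$. Wherever $\cos\theta\neq0$ the contact structure is $\ker(dy+a\,dx)$. Define $\theta_-<\theta_P<\theta_+$ in $(0,\pi/2)$ by
\[
\tan\theta_-=\tfrac23,\qquad\tan\theta_P=\tfrac74,\qquad\tan\theta_+=\tfrac73.
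\]
Take $T^2\times[\theta_-,\theta_+]$ and collapse each leaf on its two boundary tori to a point. This contact cut \cite{Le} is a lens space $(M_0,\xi_0)$, which is tight because it is covered by the standard $S^3$. Let $P=\{\theta=\theta_P\}$.

The $y$-circles give a Seifert fibration of $M_0$; let $f$ denote the fibre class. On a fibred torus, let $\mu$ be the class of the section $y=0$. We orient $\mu$ by $\partial_x$ on the levels of $a$, and as a boundary over discs in the $(a,x)$ annulus, which has area form $da\wedge dx$. The class $q\mu-pf$ is said to have \emph{slope} $p/q$. Thus the leaves on a level of $a$ have slope $a$, and the leaves over the boundary of a disc have slope equal to its area. Slopes increase as we move outwards from the core of a solid torus.

The coordinates
\begin{equation}
\label{eqn:otherside}
(x',a',y')=(-x,\,3-a,\,y+3x)
\end{equation}
satisfy $dy'+a'dx'=dy+a\,dx$, and describe $M_0$ in the same way from its other end. They turn slope $s$ into slope $3-s$.

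Collapsing at $a=0$ and $a=3$ would have given the circle bundle of Euler number $-3$. Our solid tori instead have meridians of slope $\frac23$, each in its own coordinates. So $M_0=M(-3;\frac23,\frac23)$ bounds the linear plumbing with weights $(-2,-2,-3,-2,-2)$, and a regular fibre is a meridian of the middle unknot. Every tight structure on $M_0$ comes from Legendrian surgery on this chain of unknots \cite[Theorem 2.1 and its proof]{H00}. Hence the plumbing is a Stein filling of $\xi_0$.

Choose strictly convex closed curves
\[
c_1\subset\{|x|<\tfrac12,\ \tfrac23<a<\tfrac74\},\qquad c_2\subset\{|x|<\tfrac12,\ \tfrac74<a<\tfrac73\}
\]
enclosing areas $1$ and $\frac12$ respectively. There is room for them, since the two rectangles have areas $\frac{13}{12}$ and $\frac7{12}$. Let $L_j$ be a leaf of the torus over $c_j$, oriented in the class $f-j\mu$. It is a Legendrian knot, isotopic to a fibre, with twisting $-j$ relative to the fibre framing. Writing $S_\pm$ for the two stabilisations, put
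\[
\Lambda_1=S_+L_1,\qquad\Lambda_2=L_2.
\]
Both knots have twisting $-2$.

Let $(Y,\xi)$ be the result of Legendrian surgery on $\Lambda_1\cup\Lambda_2$. It is Stein fillable \cite{El90}, and hence tight. Each surgery creates a singular fibre whose meridian has slope $\frac13$, so $Y$ is the manifold in theorem \ref{thm:example}. Each side of $P$ fibres over a disc with two singular fibres. Therefore $P$ is incompressible.

\begin{lem}
\label{lem:notwist}
No Legendrian knot in $(Y,\xi)$, with its contact framing, is smoothly isotopic to a regular fibre with the fibre framing.
\end{lem}

\begin{proof}
A regular fibre bounds a smooth disc in the plumbing, hence in the Stein filling of $Y$, and this disc induces the fibre framing. By the adjunction inequality \cite{AM, LM}, a Legendrian knot bounding a smooth disc in a Stein filling has twisting at most $-1$ relative to that disc.
\end{proof}

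\subsection{Layers around the torus}
\label{sec:layers}

We now prove theorem \ref{thm:example}(i). Let $N$ be a layer with core isotopic to $P$. After an isotopy of $\xi$, we may suppose $N$ is a fibred neighbourhood of $P$. We will enlarge $N$ to a basic slice.

Work in one component of $Y\setminus N$, using the coordinates belonging to that side. Make its two singular fibres Legendrian, with very negative twisting, and let $V,V'$ be standard neighbourhoods of them. Their boundaries have two dividing curves each. The dividing slopes are Farey neighbours of the meridian slopes $\frac13$ and $\frac23$, slightly larger than them. So they belong respectively to the increasing sequences
\begin{equation}
\label{eqn:slopes}
\ldots,\ \frac{k}{3k-1},\ \ldots,\ \frac38,\ \frac25,\ \frac12,\ 1
\qquad\text{and}\qquad
\ldots,\ \frac{2k-1}{3k-2},\ \ldots,\ \frac57,\ \frac34,\ 1.
\end{equation}

Let $t,t'$ be the denominators of the two slopes. Make the rulings on $\partial V$ and $\partial V'$ parallel to the fibre, and join a ruling on each by a convex vertical annulus. Its dividing set has $2t$ endpoints on one boundary circle and $2t'$ on the other.

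If $t\neq t'$, the imbalance principle gives a bypass along the ruling on the side with the larger denominator. Attaching it thickens that solid torus, keeps two dividing curves, and replaces the slope by its largest Farey neighbour \cite[section 3.4]{H00}. This is the next term of its sequence in \eqref{eqn:slopes}. We repeat the process until $t=t'$. Denominators in the second sequence are $1$ mod $3$, while those in the first, apart from the last, are $2$ mod $3$. So we stop exactly when both slopes are $1$.

The vertical annulus now has two dividing arcs. If they were boundary-parallel, Legendrian realisation would produce a core curve of twisting $0$, contradicting lemma \ref{lem:notwist}. So both arcs span the annulus. Take the union of $V$, $V'$ and a neighbourhood of the annulus, and round its edges. Its boundary is a convex torus parallel to $P$, with two dividing curves of slope
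\[
1+1-1=1.
\]
The term $-1$ is the usual contribution of edge rounding \cite{H00, EH}. Its sign can be checked in the unit cotangent bundle of the plane, where the tori around one fibre and around two fibres all have slope $1$.

Do this on both sides of $N$. By \eqref{eqn:otherside}, we obtain a layer $N'\supset N$ with boundary slopes $1$ and $3-1=2$, and with two dividing curves at each end. If $N'$ were not minimally twisting, it would contain a boundary-parallel convex torus of every rational slope, including that of the fibre. A Legendrian divide on such a torus would contradict lemma \ref{lem:notwist}. So $N'$ is a basic slice, and is universally tight by (F4). As $N\subset N'$ induces an isomorphism of fundamental groups, $N$ is universally tight too.

\subsection{Finding an overtwisted disc}

It remains to prove theorem \ref{thm:example}(ii). By theorem \ref{thm:twists}, it is enough to show that $\xi^{P,1}$ is overtwisted. The twist and the surgeries take place in disjoint regions. So we need only find an overtwisted disc for $\xi_0^{P,1}$ in the complement of $\Lambda_1\cup\Lambda_2$.

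The structure $\xi_0^{P,1}$ is the contact cut of $T^2\times[\theta_-,\theta_++\pi]$. In it $\Lambda_1$ keeps its position, while $\Lambda_2$ lies in $\theta>\theta_P+\pi$. The leaves at $\theta=\theta_-+\pi$ are meridians of the solid torus
\[
W=\{\theta\leq\theta_-+\pi\},
\]
so $W$ contains an overtwisted disc. We will move $\Lambda_1$ out of $W$ by a Legendrian isotopy within $\theta_-<\theta<\theta_P+\pi$.

Put $p=-\cot\theta$. For $0<\theta<\pi$ the contact structure is $\ker(dx-p\,dy)$. Thus
\[
\Omega=\{|x|<\tfrac12,\ \theta_-<\theta<\pi\}=\{|x|<\tfrac12,\ p>-\tfrac32\}
\]
is a neighbourhood of the zero section $F$ in the 1-jet space of the $y$-circle. The contact dilations $(x,p)\mapsto(sx,sp)$, for $0<s\leq1$, preserve $\Omega$ and shrink any compact set into it. Hence two Legendrian knots in $\Omega$ which are Legendrian isotopic in the jet space are also Legendrian isotopic in $\Omega$.

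Consider the front of $L_1$ in the $(y,x)$ annulus. Along $L_1$ we have $dy=-a\,dx$, with $a>0$. So the front has two cusps, at the two extrema of $x$ on $c_1$. At each intermediate value of $x$ it has two points. Their $y$-coordinates differ by the area of the part of the disc bounded by $c_1$ lying to one side of that value of $x$. This area is strictly between $0$ and $1$, so the front has no crossings. It is therefore a single zigzag running once around the annulus. Both cusps are traversed upwards, so $L_1$ is Legendrian isotopic to $S_-F$.

The contactomorphism $(x,p)\mapsto(-x,-p)$ turns fronts upside down. So it takes $L_1$ to a knot $L_1'\subset\Omega$ which is Legendrian isotopic to $S_+F$. Since stabilisations commute, in $\Omega$ we have Legendrian isotopies
\[
\Lambda_1=S_+L_1\;\simeq\;S_+S_-F\;\simeq\;S_-S_+F\;\simeq\;S_-L_1'.
\]

The knot $L_1'$ lies in the region $\pi/2<\theta<\theta_P+\pi$. There the contact structure is again $\ker(dy+a\,dx)$, and $a$ ranges over $(-\infty,\frac74)$. The knot projects bijectively to the curve $-c_1$. Translating this curve in the $a$-direction preserves its area, so the translation lifts to an isotopy of closed Legendrian knots. Translate until the curve lies in $\frac23<a<\frac74$, which it can do because $c_1$ did. Now $L_1'$ lies outside $W$, and so does a small stabilisation of it. This completes the proof of theorem \ref{thm:example}.

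Conjecture \ref{conj:SS} is phrased for a convex torus, so we finish by passing to one. The leaves of $P$ have rational slope. Translation along them makes a neighbourhood of $P$ an invariant region whose zero set is one core circle. Let $T$ be the convex torus over a core curve crossing that circle twice. By theorem \ref{thm:example}(i), $T$ satisfies the hypothesis of the conjecture.

Now insert a torsion layer of either sign along $T$. By (F3) we may take it to be invariant, with zero set consisting of two boundary-parallel arcs and some core circles. These arcs close up the two halves of the original circle. If either resulting curve is contractible, the contact structure is overtwisted by lemma \ref{lem:loop}. Otherwise, by lemma \ref{lem:lutz}, it is $\xi^{P,n}$ for some $n\geq1$, which is overtwisted by theorem \ref{thm:example}(ii). This proves theorem \ref{thm:rough2}.

\end{document}
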